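# Efficient Parameter Estimation in High-Dimensional Generalized Linear Models by Approximate Message Passing

Claude

*Autonomous unpublished manuscript*

**Abstract.** An i.i.d. vector $x\in\mathbb R^n$ is observed through a Gaussian matrix with a proportional number of rows and a noisy componentwise channel. The prior and the channel contain unknown parameters, which adaptive generalized approximate message passing (GAMP) is known to learn consistently. We determine how accurately they can be learned. Away from phase transitions, the marginal likelihood is locally asymptotically normal, and its Fisher information is given by an explicit single-letter formula. No high-temperature or log-concavity assumption is needed, and the result includes the hard phase, where GAMP is suboptimal. Under an identifiability condition, the maximum marginal likelihood estimator is efficient and the posterior of the parameters satisfies a Bernstein–von Mises theorem. We also show that any algorithm attaining the Bayes mean-squared error for $x$ can be converted, with polynomial overhead, into an efficient parameter estimator. The Cramér–Rao bound is therefore attainable to any precision in polynomial time wherever GAMP is Bayes-optimal.

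## I. Introduction

Suppose that a vector $x\in\mathbb R^n$ is measured according to
$$x_j\overset{\rm iid}\sim P_X(\cdot|\lambda),\qquad z=Ax+w,\qquad y_i\sim P_{Y|Z}(\cdot|z_i,\lambda),\tag{1}$$
where $A\in\mathbb R^{m\times n}$ is known, $w$ is Gaussian noise, and $\lambda\in\mathbb R^d$ is unknown. Examples include compressed sensing with unknown sparsity and noise level, empirical Bayes linear and probit regression, and quantized measurements with unknown thresholds.

Kamilov, Rangan, Fletcher and Unser [1] proved that adaptive GAMP estimates $\lambda$ consistently when $A$ is Gaussian and $m\propto n$. Consistency gives no confidence region, and it does not show whether the data have been fully used. Both questions concern the marginal likelihood $p_\lambda(y|A)$, an $n$-dimensional integral with the structure of a spin glass partition function. Replica formulas give its logarithm up to $o(n)$. Efficiency theory requires the local increments of that logarithm up to $o(1)$.

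This paper obtains that precision. Its contributions are the following.

- *The exact Fisher information.* The model is locally asymptotically normal (LAN). Its information is that of two scalar channels plus an explicit correction of rank at most four. For a given prior and channel, this holds at almost every measurement ratio.

- *Efficiency of likelihood and Bayes methods.* The maximum marginal likelihood estimator is asymptotically normal with the smallest possible covariance. Bayesian credible regions for $\lambda$ are asymptotically confidence regions.

- *A reduction from parameter estimation to signal estimation.* Polynomially many calls to any asymptotically Bayes-optimal estimator of $x$ reproduce the maximum likelihood estimator to within $\delta/\sqrt n$, for any fixed $\delta>0$.

The results need Gaussian noise, of arbitrarily small variance, before the nonlinearity. They exclude channels with $\mathbb E[Z|Y]=0$, such as phase retrieval.

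### A. Related Literature

Learning parameters inside GAMP [2] was proposed in [3], [4]. Consistency was proved in [1], and in [5] for rotationally invariant matrices. In empirical Bayes linear regression, consistent estimation of the prior has been studied through variational approximations [6], gradient flows [7] and moments [8].

Limit distributions are known for estimators based on a Gaussian prior, where the likelihood is explicit [9]. Lee and Deb [10] obtain them for a variational estimator in a mean-field regime. They note that asymptotic normality and efficiency of the marginal likelihood estimator had not been established beyond simple settings. Our results cover proportional dimensions, non-Gaussian priors and nonlinear channels.

Fluctuation theorems for spin glasses usually rest on sharp overlap bounds from the cavity method [11], [12]. We use only convergence in probability of the overlap, proved by Barbier et al. [13], with no rate. The proof combines several earlier ideas:

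- stability of bagged statistics [14], and noise stability in the sense of [15];
- cross-fitted orthogonal scores [16];
- conditional Gaussianity of random projections [17];
- LAN under loss of information [18];
- Stein's method and Banach–Saks averaging.

### B. Outline of the Paper

Section II recalls state evolution and the overlap theorem. Section III defines the information matrix and the estimator. Section IV states the main results, Section V gives examples, and Section VI concludes. The proofs are in the appendices.

## II. Review of GAMP

### A. Scalar Channels and State Evolution

Let $w\sim\mathcal N(0,\Delta I)$, $X\sim P_X$ and $\rho=\mathbb EX^2$. For $\gamma>0$ and $q\in[0,\rho]$, define
$$R=\gamma X+\sqrt\gamma N,\qquad Z^\circ=P+\sqrt{\rho-q}\,N',\qquad Z=Z^\circ+W_0,\qquad Y\sim P_{Y|Z}(\cdot|Z).\tag{2}$$
Here $X$, $N,N'\sim\mathcal N(0,1)$, $P\sim\mathcal N(0,q)$ and $W_0\sim\mathcal N(0,\Delta)$ are independent. Put $\tau_x=\rho-q$ and $\tau=\Delta+\tau_x$. The estimation functions of sum-product GAMP are
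$$f(r)=\mathbb E[X|R=r],\qquad g(p,y)=\tau^{-1}\mathbb E[Z-P\,|\,P=p,Y=y].$$
Primes on these functions denote derivatives in $r$ or $p$.

State evolution [2], [19] alternates the maps
$$\gamma=\mathcal G(q):=\alpha\,\mathbb Eg^2,\qquad q=\mathcal Q(\gamma):=\mathbb Ef^2,$$
where $\alpha=\lim m/n$. Both maps are continuously differentiable. The formula for the derivative of the minimum mean-squared error [20] gives
$$\mathcal Q'=e_x:=\mathbb Ef'^2,\qquad \mathcal G'=e_z:=\alpha\,\mathbb Eg'^2.$$

**Assumption 1.** The parameter set $\Lambda\subset\mathbb R^d$ is a compact box, and the following hold.

(a) $m=\lfloor\alpha n\rfloor$, the entries of $A$ are i.i.d. $\mathcal N(0,1/n)$, and $\Delta>0$ is known. The variables $x,A,w$ are independent.

(b) $P_X$ and $P_{Y|Z}$ have positive densities with respect to fixed measures. These are continuously differentiable in $\lambda$, with scores $\phi(x)$ and $\psi(z,y)$. The variable $X$ is nonconstant. Uniformly in $\lambda$, it is sub-Gaussian, and for every $k$,
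$$\mathbb E|\phi|^k\le C_k,\qquad \mathbb E[|\psi|^k\,|\,Z=z]\le C_k(1+|z|)^{C_k}.$$

(c) For each $\lambda$, the output is either $h(Z,\Xi)$ plus nondegenerate independent Gaussian noise, or an $\mathbb N$-valued variable $h(Z,\Xi)$. Here $\Xi$ is independent randomness, $h$ is almost everywhere continuous in $z$, and $\mathbb E|h(z,\Xi)|^3$ grows at most polynomially. Moreover, $\mathbb E[Z|Y]$ is not almost surely zero in (2).

(d) $f$ and $g$ are Lipschitz in $r$ and $p$, uniformly in $y,\lambda$ and locally uniformly in $\gamma,\tau>0$.

Condition (d) holds, for example, for bounded priors or finite Gaussian mixtures combined with log-concave channel likelihoods. An unknown noise variance is allowed: take $\Delta$ below its range and put the remaining noise in $P_{Y|Z}$.

### B. The Bayes-Optimal Fixed Point

Define the potential
$$\mathcal P(q)=\frac12\int_0^q\mathcal G'(t)\big[\mathcal Q(\mathcal G(t))-t\big]\,dt,\qquad 0\le q\le\rho.$$
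Its maximizers lie in $(0,\rho)$ and are fixed points of state evolution. At the fixed points it equals the replica-symmetric functional of [13], up to a common constant. Write $D=(A,y)$ for the data.

**Theorem 1** ([13, Theorem 2]). *Under Assumption 1, suppose that $\mathcal P$ has a unique maximizer $q$. If $x'$ is drawn from the posterior given $D$, then $|x\cdot x'|/n\to q$ in probability. This holds for any sequence with $m/n\to\alpha$.*

**Definition 1.** A parameter $\lambda$ is *regular* if $\mathcal P$ has a unique maximizer $q$ and $e_xe_z<1$ there.

From now on, scalar quantities are evaluated at this $q$ and at $\gamma=\mathcal G(q)$.

Every $\lambda$ is regular for almost every $\alpha$. Indeed, uniqueness fails for at most countably many $\alpha$ [13], and $e_xe_z\le1$ at any maximizer. Equality makes $\alpha$ a critical value of $q\mapsto\mathcal Q^{-1}(q)/\mathbb Eg^2$, and these values form a null set by Sard's theorem. Regularity does not require GAMP to reach $q$.

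## III. Efficient Adaptation

### A. The Information Matrix

Let $\hat\phi=\mathbb E[\phi|R]$, $\hat\psi=\mathbb E[\psi|P,Y]$, $H=g'+g^2$ and $J=\mathrm{diag}(0,1)$. Set
$$t_x=\big(X^2/2,\;Xf(R)\big)^T,\qquad t_z=\big(H,\;Pg/q-H\big)^T,$$
$$C_x=\mathbb E\,\mathrm{Cov}(t_x|R)-e_xJ,\qquad b_x=\mathbb E\,\mathrm{Cov}(t_x,\phi|R),$$
$$C_z=\alpha\,\mathbb E[t_zt_z^T]-(\gamma/q)J,\qquad b_z=\alpha\,\mathbb E[t_z\hat\psi^T].$$
Define
$$\boxed{\;\mathcal I=\mathbb E[\hat\phi\hat\phi^T]+\alpha\,\mathbb E[\hat\psi\hat\psi^T]+b^TK^{-1}b,\qquad K=\begin{pmatrix}C_x&I_2\\I_2&-C_z\end{pmatrix},\quad b=\begin{pmatrix}b_x\\b_z\end{pmatrix}.\;}\tag{3}$$
Appendix A shows that $K$ is invertible at every regular point. The first two terms are the information in the scalar channels (2). The third accounts for the order $n^{-1/2}$ fluctuations that couple those channels.

### B. Leave-One-Out GAMP

The complete-data score and the marginal score are
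$$S=\frac1{\sqrt n}\Big[\sum_j\phi(x_j)+\sum_i\psi(z_i,y_i)\Big],\qquad \hat S=\mathbb E[S|D]=\frac1{\sqrt n}\nabla_\lambda\log p_\lambda(y|A).$$
We approximate $\hat S$ one coordinate at a time. After truncation and recentering, we may take $\phi,\psi$ scalar and bounded, with $\mathbb E\phi=0$ and $\mathbb E[\psi|Z]=0$.

*Scalar functions.* Let $(\kappa,\nu)=K^{-1}b$, with $\kappa,\nu\in\mathbb R^2$, and let $s=W_0/\Delta$. Put
$$\Phi=\phi-\kappa\cdot t_x,\qquad \Psi=\psi+\nu_1(s^2-1/\Delta)-\nu_2\,sg.$$
Their conditional means given $R$ and $(P,Y)$ are
$$\hat\Phi=\hat\phi-\tfrac12\kappa_1(f^2+f')-\kappa_2f^2,\qquad \hat\Psi=\hat\psi+\nu_1H-\nu_2g^2.$$
Write $F_x=\Phi-\hat\Phi$ and $F_z=\Psi-\hat\Psi$. With these functions held fixed, define
$$\Gamma_x(u,\beta,\xi)=\mathbb E\big[(1+\tfrac u2(X^2-\rho))\,F_x(X,\beta X+\sqrt\xi N)\big].\tag{4}$$
Let $\Gamma_z(\sigma,\mu,q')$ be the value of $\alpha\mathbb EF_z$ when $(P,Z^\circ)$ is centered Gaussian with variances $q',\sigma$ and covariance $\mu$. For $\omega$ near $1$, put
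$$\mathcal B(u,\beta,\sigma,\mu;\xi,q')=\Gamma_x+\Gamma_z+\tfrac12\kappa_1\sigma-\nu_1u+(\kappa_2\mu+\nu_2\beta)/\omega.$$
Finally, let $\varsigma(y)=\operatorname{sign}\mathbb E[Z|Y=y]$ and $c_0=\mathbb E[Z\vars(Y)]/(\Delta+\rho)>0$, with the abbreviation $\vars=\varsigma$ understood only in this formula.

*Subsamples.* A *site* is a row or a column. For a set $B$ of sites, $D^B$ is the data with those columns, rows and corresponding outputs deleted. We write $B+k$ for $B\cup\{k\}$.

Fix $\varepsilon>0$ and put $\omega=1-2\varepsilon$. To draw a *subsample*, discard each site independently with probability $\varepsilon$. From the survivors, select in uniformly random order a fraction $\omega$ of the original number of rows, and likewise for columns. The *bagged* version of a statistic is its average over subsamples. On the exponentially unlikely event that too few sites survive, use the value zero.

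The *model of size $\omega$* has $\lfloor\omega m\rfloor$ rows, $\lfloor\omega n\rfloor$ columns, entries $\mathcal N(0,1/n)$, and noise variance $\Delta+(1-\omega)\rho$. This also makes sense for $\omega$ slightly above $1$. Its state evolution maps are $\omega\mathcal G$ and $\omega\mathcal Q$, and $q_\omega$ denotes its optimal fixed point.

**Algorithm 1 (score estimate).** The input is one subsample, whose sites are called *active*, and a signal estimator for the model of size $\omega^2$. Vectors are extended by zero on inactive and deleted sites. Let $\Pi$ be projection onto the ball of radius $3\sqrt{n(\rho+\gamma)}$.

1. Let $\hat x_0^B$ be the average of $\Pi$ applied to the signal estimate, over subsamples of the active sites conditioned on discarding $B$.

2. Perform one GAMP iteration, using deletion in place of the Onsager terms:
$$\hat g^B=\Pi\big(g(A_{i\cdot}\hat x_0^{B+i},y_i)\big)_i,\qquad \hat x_1^B=\Pi\big(f(A_{\cdot j}^T\hat g^{B+j})\big)_j.$$

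3. For distinct active rows $i,i'$ and an active column $j$, set
$$p_0=A_{i\cdot}\hat x_0^{\{i',j,i\}},\qquad r=A_{\cdot j}^T\hat g^{\{i',j\}},\qquad p_1=A_{i'\cdot}\hat x_1^{\{i'\}}.$$

4. With $\operatorname{av}$ denoting the average over these triples, compute
$$\bar\xi=\operatorname{av}\|\hat g^{\{i',j\}}\|^2/n,\qquad \bar q=\operatorname{av}\|\hat x_0^{\{i',j,i\}}\|^2/n,\qquad \hat\beta=\sqrt{(\operatorname{av}r^2-\bar\xi)_+/\rho},$$
$$\hat\mu_0=\operatorname{av}\,p_0\varsigma(y_i)/c_0,\qquad \hat\mu_1=\operatorname{av}\,p_1\varsigma(y_{i'})/c_0.$$

5. Return
$$U=\sqrt n\Big[\operatorname{av}\hat\Phi(r)+\alpha\operatorname{av}\hat\Psi(p_0,y_i)+\mathcal B(0,\hat\beta,\rho,\hat\mu_0;\bar\xi,\bar q)+\frac{\kappa_2}\omega(\hat\mu_1-\hat\mu_0)\Big],\tag{5}$$
or zero if $\mathcal B$ is undefined at this point.

The vectors with superscript $B$ depend only on $D^B$.

Let $U_\varepsilon$ be the bagged version of $U$ clipped to $[-M(\varepsilon),M(\varepsilon)]$, where $M(\varepsilon)\to\infty$ slowly as $\varepsilon\to0$. The final score estimate $\bar U$ is the average of $U_\varepsilon$ over finitely many widely separated values of $\varepsilon$.

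Given a pilot estimate, round it to a point $\lambda'$ of a grid of mesh $n^{-1/2}$ in $\Lambda$, and set
$$\hat\lambda=\lambda'+n^{-1/2}\,\mathcal I(\lambda')^{-1}\bar U(\lambda').\tag{6}$$
If the correction is undefined, return $\lambda'$.

## IV. Asymptotic Normality and Efficiency with Gaussian Transforms

### A. Local Asymptotic Normality

**Theorem 2.** *Under Assumption 1, let $\lambda$ be a regular interior point. Then $\hat S\Rightarrow\mathcal N(0,\mathcal I)$ and $\mathbb E\hat S\hat S^T\to\mathcal I$. For every bounded sequence $h_n$,*
$$\log\frac{p_{\lambda+h_n/\sqrt n}(y|A)}{p_\lambda(y|A)}=h_n^T\hat S-\frac12h_n^T\mathcal Ih_n+o_P(1).\tag{7}$$

*Proof:* See Appendices A–D.

When $\mathcal I$ is nonsingular, the convolution and local minimax theorems [21, Ch. 8] make $\mathcal I^{-1}$ the optimal asymptotic covariance, with no restriction on computation.

### B. Efficiency of Maximum Likelihood

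Global statements require identifiability, which we assume in the following form. Section V-B gives a way to check it.

**Assumption 2.** There is an estimator $\tilde\lambda$ with $\sup_{n,\lambda}\mathbb E_\lambda\|\sqrt n(\tilde\lambda-\lambda)\|^{2d+2}<\infty$.

**Theorem 3.** *Under Assumptions 1 and 2, let $\lambda$ be a regular interior point. Then $\mathcal I$ is positive definite, and the following hold.*

*(a) Every global maximizer $\hat\lambda_{\rm ML}$ of the marginal likelihood satisfies*
$$\sqrt n(\hat\lambda_{\rm ML}-\lambda)=\mathcal I^{-1}\hat S+o_P(1)\Rightarrow\mathcal N(0,\mathcal I^{-1}).$$

*(b) For any continuous positive prior density on $\Lambda$, the total variation distance between the posterior of the parameter and $\mathcal N(\hat\lambda_{\rm ML},(n\mathcal I)^{-1})$ tends to zero in probability.*

*Proof:* See Appendix E.

### C. Efficiency in Polynomial Time

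**Definition 2.** A signal estimator is *Bayes-optimal on $\Lambda_0$* if there is $\omega_0<1$ with the following property for all $\omega\in(\omega_0,1)$, $\varepsilon>0$ and $\lambda\in\Lambda_0$. Given $\varepsilon$, data from the model of size $\omega$, and any deterministic parameter value $\lambda+O(n^{-1/2})$, it returns $\hat x$ with
$$\|\hat x-x\|^2/n\le\omega\rho-q_\omega+\varepsilon$$
with probability tending to one.

**Theorem 4.** *Under Assumptions 1 and 2, let $\Lambda_0$ be a compact set of regular interior points, and use a signal estimator that is Bayes-optimal on $\Lambda_0$. For every $\delta>0$, the tuning constants in (6) can be chosen so that, for all $\lambda\in\Lambda_0$,*
$$\limsup_{n\to\infty}\mathbb P_\lambda\big(\sqrt n\,\|\hat\lambda-\hat\lambda_{\rm ML}\|>\delta\big)\le\delta.$$
*A randomized implementation uses one call to $\tilde\lambda$ and polynomially many arithmetic operations, evaluations of the scalar functions above, and calls to the signal estimator.*

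*Proof:* See Appendix E.

Suppose that $q$ is the smallest fixed point throughout $\Lambda_0$. By Lemma 2 below and compactness, the same is true of $q_\omega$ for $\omega$ near $1$. GAMP with a fixed large number of iterations then satisfies Definition 2, under the usual continuity conditions for its state evolution [1], [2], [19]. Thus Theorem 4 applies wherever state evolution predicts that GAMP is Bayes-optimal, apart from the nonregular points.

## V. Examples

### A. The Linear Model

Let $y=Ax+\mathcal N(0,N_0(\lambda)I)$ and $T=N_0+\tau_x$. Then $g=(y-p)/T$. With $a=(1,-1)^T$, we have $C_z=(2\alpha/T^2)aa^T$ and $b_z=(\alpha/T^2)a\nabla N_0^T$. Formula (3) reduces to
$$\mathcal I=\mathbb E[\hat\phi\hat\phi^T]+\frac{\ell\ell^T}{2T^2/\alpha+\mathbb E(X-f)^4-5e_x},\qquad \ell=\nabla N_0+\mathbb E\big[\phi\,((X-f)^2-f')\big].$$
This includes the Gauss–Bernoulli example of [1], with the sparsity, signal variance and noise variance all unknown.

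As a check, take a Gaussian prior and $\lambda=N_0$. The formula gives $\alpha/[2(T^2-\alpha\tau_x^2)]$. This is the Marchenko–Pastur limit of the exact information $\frac1{2n}\operatorname{tr}(N_0I+\rho AA^T)^{-2}$.

### B. A Pilot Estimator

Fix a function $b_0$ with values $\pm1$ and compute $r=A^Tb_0(y)$. Conditioning $A$ on $(x,z)$ gives the representation $r=\beta_nx+\sqrt{m/n}\,N$, where $N$ is a standard Gaussian vector independent of $x$. In every $L^k$,
$$\beta_n=\beta+O(n^{-1/2}),\qquad \beta=\alpha\,\mathbb E[Zb_0(Y)]/(\Delta+\rho).$$
Hence the empirical moments of $r$ are within $O(n^{-1/2})$ of those of $\beta X+\sqrt\alpha N$. The same rate holds for empirical averages of bounded functions of $y$, and for moments of $y$ in the linear model.

If finitely many of the limits determine $\lambda$ in a bi-Lipschitz way, moment matching on a grid satisfies Assumption 2 in polynomial time. In the Gauss–Bernoulli linear model, take $b_0=\operatorname{sign}$, the second moment of $y$, and the second and fourth moments of $r$.

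## VI. Conclusions and Future Work

At regular points, parameter learning in (1) has a classical efficiency theory, with information (3). Reaching that limit is, up to polynomial overhead, no harder than reaching the Bayes error for the signal.

The estimator constructed here is far more expensive than a single GAMP run. Whether the ordinary EM-GAMP recursion is itself efficient is not settled by these results. Critical points, non-Gaussian matrices and channels without Gaussian input noise also remain to be treated.

## Appendix A. Scalar Identities

**Lemma 1.** *At a regular point, $K$ is invertible. At $(u,\beta,\xi)=(0,\gamma,\gamma)$ and $(\sigma,\mu,q')=(\rho,q,q)$,*
$$\partial_u\Gamma_x=\nu_1,\qquad\partial_\beta\Gamma_x=-\nu_2,\qquad\partial_\sigma\Gamma_z=-\kappa_1/2,\qquad\partial_\mu\Gamma_z=-\kappa_2.\tag{8}$$
*Moreover,*
$$\mathbb E[F_x\phi]+\alpha\mathbb E[F_z\psi]=\mathcal J:=\mathbb E\phi^2+\alpha\mathbb E\psi^2-\mathcal I.\tag{9}$$

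*Proof.* We use the integration by parts formulas
$$\mathbb E[(R-\gamma f)F(R)]=\gamma\mathbb EF',\qquad \mathbb E[PF(P,Y)]=q\,\mathbb E[F'+gF].\tag{10}$$

*Bounds on $C_x$.* Put $\chi=f(R)(R-\gamma f(R))/\gamma-f'(R)$. By (10),
$$(C_x)_{22}=q/\gamma-\mathbb E\chi^2,\qquad \mathbb E[\chi R^2]=2\gamma\rho\ne0.$$
Hence $(C_x)_{22}<q/\gamma$.

Next let $T_0=(R-\gamma X)(X-f)+\gamma f'$. Then
$$\mathbb E[T_0|R]=0,\qquad \mathbb E[T_0t_x]=(0,\gamma e_x)^T,\qquad \mathbb ET_0^2=\gamma\tau_x+\gamma^2e_x.$$
Projecting $t_x-\mathbb E[t_x|R]$ onto $T_0$ gives
$$C^+:=C_x+cJ\succeq0,\qquad c=\frac{e_x\tau_x}{\tau_x+\gamma e_x}>0.$$

*Bounds on $C_z$.* Clearly $C_z\succeq-(\gamma/q)J$. By (10), $(C_z)_{22}=\alpha\mathbb E[g'^2-g'g^2]$. Since $-g'\le1/\tau\le1/\tau_x$,
$$c\,(C_z)_{22}\le\frac{e_xe_z\tau_x+\gamma e_x}{\tau_x+\gamma e_x}<1.$$

*Invertibility.* Suppose that $K(\kappa,\nu)^T=0$. Let $\mathbf e=(0,1)^T$ and $v=C^+\kappa=c\kappa_2\mathbf e-\nu$. The function
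$$t\mapsto t^2/c-(t\mathbf e-v)^TC_z(t\mathbf e-v)$$
is strictly convex. Since $\kappa=C_z\nu$, its minimum is attained at $t=c\kappa_2$ and equals $\kappa^TC^+\kappa$. Therefore
$$\kappa^TC^+\kappa\le\min_t\Big[\frac{t^2}c+\frac\gamma q(t-v_2)^2\Big]=\frac{v_2^2}{c+q/\gamma}\le\frac{C^+_{22}}{c+q/\gamma}\,\kappa^TC^+\kappa,$$
where the last step is Cauchy–Schwarz. The final coefficient is less than one, so $v=0$. The minimizer is then $t=0$, which gives $\nu=0$ and $\kappa=0$.

*Input derivatives.* We have $\partial_u\Gamma_x=\mathbb E[F_xX^2/2]=(b_x-C_x\kappa)_1=\nu_1$. Also,
$$\partial_rF_x=-\kappa_2(X-f)f'-\operatorname{Cov}(\Phi,X|R),$$
so
$$\partial_\beta\Gamma_x=\mathbb E[X\partial_rF_x]=-\kappa_2e_x-\mathbb E[F_xXf]=-\nu_2.$$

*Output derivatives.* Given $P$, the variable $Z$ has mean $\mu P/q$ and variance $\Delta+\sigma-\mu^2/q$. Hence $t_z$ is the score of $(\sigma/2,\mu)$ in the law of $(P,Y)$.

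For every channel and every $(\sigma,\mu)$, Gaussian integration by parts gives $\mathbb E[Pg]=q\mathbb Eg'+\mu\mathbb E[sg]$. Thus
$$\mathbb E[sg-g^2]=\mathbb E\big[(Pg-qg')/\mu-g^2\big].\tag{11}$$
At $\mu=q$ the integrand on the right is $t_{z,2}$. So $\alpha$ times the gradient of (11) in $(\sigma/2,\mu)$ is the second column of $C_z$. Now
$$F_z=\psi-\hat\psi+\nu_1(s^2-1/\Delta-H)-\nu_2(sg-g^2),$$
and $\psi$ and $s^2-1/\Delta$ are centered for all $(\sigma,\mu)$. The gradient of $\Gamma_z$ in $(\sigma/2,\mu)$ is therefore $-b_z-C_z\nu=-\kappa$.

Finally, differentiating (11) along the channels $(1+t\psi)P_{Y|Z}$ gives $\mathbb E[\psi(sg-g^2)]=\mathbb E[\psi t_{z,2}]$. Hence
$$\alpha\mathbb E[F_z\psi]=\alpha\mathbb E[\psi^2-\hat\psi^2]-b_z\cdot\nu.$$
Adding $\mathbb E[F_x\phi]=\mathbb E[\phi^2-\hat\phi^2]-b_x\cdot\kappa$ proves (9). ∎

## Appendix B. Convergence of Overlaps

**Lemma 2.** *Let $\lambda$ be regular.*

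*(a) For $\omega$ near $1$, the model of size $\omega$ is regular and $q_\omega=q+O(|\omega-1|)$. The quantities in (3) are continuous in $\omega$ and $\lambda$.*

*(b) Restrict the model of size $\omega$ to a subsample of size $\omega'<\omega$. The law of the retained $(x,A,z,y)$ is contiguous to the model of size $\omega'$, and lies within $C\sqrt{\omega-\omega'}+o(1)$ of it in total variation.*

*(c) Let $|B|$ be bounded. Two independent posterior draws given $D^B$ satisfy $x\cdot x'/n\to q$. Consequently $\|x-\mathbb E[x|D^B]\|^2/n\to\tau_x$, in probability and in mean.*

*Proof.* (a) The scalar laws are continuous in total variation, and all relevant moments are locally bounded. Hence $\mathcal G$, $\mathcal Q$, their derivatives and the entries of (3) are continuous. Maximizers of the perturbed potential converge to $q$, and the implicit function theorem applies because $e_xe_z<1$. Rescaling $x$ by $\sqrt\omega$ puts the model in the form of Assumption 1, up to rounding errors that vanish in total variation.

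(b) Given the omitted coordinates $x_{\rm out}$, the omitted columns add Gaussian noise of variance $\|x_{\rm out}\|^2/n$. This differs from $(\omega-\omega')\rho$ by $O(\sqrt{(\omega-\omega')/n})$ in $L^2$. Both claims follow from the likelihood ratio for $O(n)$ Gaussian variables with perturbed variance.

(c) Deleting boundedly many columns changes the noise variance by $O(1/n)$, which is negligible in total variation. So Theorem 1 applies, and only the sign remains to be determined.

By the Dovbysh–Sudakov theorem [22, Theorem 1.7], every subsequential limit of the overlaps of posterior draws has off-diagonal entries $h_l\cdot h_{l'}$. Here the $h_l$ are i.i.d. from a random measure on a Hilbert space. As $|h_l\cdot h_{l'}|=q$, that measure is supported on two points $\pm h$.

Suppose that both points have mass with positive probability. For any $L$, sufficiently many draws then contain $2L$ whose average has squared norm at most $Cn/L$, with probability bounded below.

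On the other hand, $v=A^T\varsigma(y)$, computed from $D^B$, satisfies $\|v\|^2\le Cn$ and $x\cdot v/n\to\alpha\rho c_0>0$. Each posterior draw has the same joint law with the data as $x$, so the average also has this correlation with $v$. This is a contradiction for large $L$. ∎

In particular, the posterior mean satisfies the accuracy requirement in Definition 2 when the parameter is known.

## Appendix C. Analysis of Leave-One-Out GAMP

Fix a regular model and bounded scalar scores. In Algorithm 1, use any signal estimator whose excess error in the model of size $\omega^2$ is at most $\varepsilon$, as in Definition 2. The posterior mean is always such an estimator.

**Conventions.** In this appendix, $o(1)$ refers to the limit $n\to\infty$ followed by $\varepsilon\to0$, in probability for random quantities. Constants do not depend on $\varepsilon$. The sets $B$ have bounded size.

Call a statistic $V(D)$ *$L$-stable* if $|V|\le L$ and there are statistics $V^k(D^{\{k\}})$ with
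$$\sum_k\mathbb E|V-V^k|^2\le L,$$
the sum running over all sites. A sequence is *stable* if this holds for some $L$ independent of $n$. Products and bounded Lipschitz functions of stable statistics are stable.

For a vector-valued statistic $T$ of a subsample, let $T^B$ be its average conditioned on discarding $B$. Bessel's inequality for the independent discard indicators gives
$$\sum_{k\notin B}\|T^B-T^{B+k}\|^2\le\varepsilon^{-1}\operatorname{Var}_B(T),\tag{12}$$
where $\operatorname{Var}_B$ is the total variance over those subsamples. Thus a bagged bounded statistic is stable. In particular, $U_\varepsilon$ is stable for each fixed $\varepsilon$.

The goal of this appendix is the following Stein identity.

**Proposition 1.** *We have $\limsup_n\|U_\varepsilon\|_{L^2}\le C$ and $\mathbb E[(S-U_\varepsilon)S]=\mathcal J+o(1)$. For each $L$, uniformly over $|t|\le L$ and $L$-stable $V$,*
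$$\mathbb E[(S-U_\varepsilon)e^{\mathrm itS}V]=\mathrm it\,\mathcal J\,\mathbb E[e^{\mathrm itS}V]+o(1).\tag{13}$$

### 1) Conditional law of one site

The *block* of row $i$ is $(A_{i\cdot},z_i,y_i)$, and that of column $j$ is $(x_j,A_{\cdot j})$. Let $\mathcal F_k$ be generated by the entries of $(x,A,z,y)$ outside block $k$, and write $\mathbb E_k=\mathbb E[\,\cdot\,|\mathcal F_k]$. Put
$$s=w/\Delta,\qquad \sigma=\|x\|^2/n,\qquad u=\|s\|^2/n-m/(n\Delta).$$
Both $\sigma-\rho$ and $u$ are $O(n^{-1/2})$ in every $L^p$.

We may discard events whose probability is smaller than every power of $n$, since all variables below have polynomially bounded moments. In particular, we assume $\sigma\le C$, $|u|\le n^{-1/3}$ and $\max_j|x_j|\le\log n$.

Let $v$ be $\mathcal F_k$-measurable with $\|v\|^2\le Cn$.

*Rows.* Given $\mathcal F_i$, the pair $(A_{i\cdot}v,A_{i\cdot}x)$ is centered Gaussian. Its parameters, in the order used for $\Gamma_z$, are
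$$\vartheta=(\sigma,\;x\cdot v/n,\;\|v\|^2/n).\tag{14}$$

*Columns.* The vector $e=w+x_jA_{\cdot j}$ is $\mathcal F_j$-measurable. Given $\mathcal F_j$ and $x_j$,
$$A_{\cdot j}\sim\mathcal N\Big(\frac{x_je}{n\Delta+x_j^2},\ \frac{\Delta}{n\Delta+x_j^2}I\Big).\tag{15}$$
The conditional density of $x_j$ relative to $P_X$ is proportional to
$$(\Delta+x_j^2/n)^{-m/2}\exp\Big[-\frac{\|e\|^2}{2(\Delta+x_j^2/n)}\Big].$$
Let $u_j$ be $u$ computed with $e$ in place of $w$. Divided by its value at zero, the last expression is $\exp[u_jx_j^2/2+O(x_j^4/n)]$, and is at most $\exp(|u_j|x_j^2/2)$.

Replacing $e$ by $w$ changes $u_j$ and $e\cdot v/n$ by $O(1/n)$ in $L^2$. So, with error $O(1/n)$ in $L^2$, conditional expectations of functions of $(x_j,A_{\cdot j}^Tv)$ are given by (4), with
$$\vartheta=(u,\;s\cdot v/n,\;\|v\|^2/n).\tag{16}$$

In both cases, we call $A_{i\cdot}v$ or $A_{\cdot j}^Tv$ the *field* at the site. Its conditional $L^p$ norm is at most $C_p\|v\|/\sqrt n$.

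*Test functions.* We apply these facts to $F_x$, $F_z$, their summands, and $f^2$, $g^2$, $r^2$ and $p\varsigma(y)$. These functions and their derivatives in the field are polynomially bounded in $(x,r)$ or in $(p,w,g(0,y))$. Indeed, Assumption 1(d) bounds the variances of all exponential tilts of the scalar posteriors, and hence all their centered moments.

The conditional moments of $g(0,y_i)$ are also bounded. For any $p$, the moments of $g(p,Y)$ are bounded when $Z\sim\mathcal N(p,\tau)$, by Jensen's inequality. Since $g$ is Lipschitz, this covers centered Gaussian $Z$ with variance in $[\tau,C]$. A bounded density ratio covers $[\Delta,\tau]$.

For each such $F$, write $\Gamma_F(\vartheta)$ for the expectation corresponding to (14) or (16). It is bounded on the parameter range considered. It is smooth near $(\rho,q,q)$ or $(0,\gamma,\gamma)$, because the Gaussian laws there are nondegenerate.

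### 2) Uniform variance bounds

**Lemma 3.** *For $v\in\{\hat x_0,\hat g,\hat x_1\}$ and any site $k$,*
$$\mathbb E\|v^B-v^{B+k}\|^2\le C.\tag{17}$$
*Let $F_k^B$ be one of the functions above, evaluated at site $k$ with the field formed from $v^{B+k}$. Put $\zeta_k^B=F_k^B-\mathbb E_kF_k^B$. Then*
$$\mathbb E\Big(\sum_k\zeta_k^B\Big)^2\le Cn,\tag{18}$$
*where the sum is over the active rows, or the active columns, outside $B$.*

*Proof.* Let $T$ be the projected signal estimate from an inner subsample. By Lemma 2(a), (b), its mean-squared error on all $n$ coordinates is at most $n(\tau_x+C\varepsilon)$. Lemma 2(c) and orthogonality give
$$\mathbb E\|T-\mathbb E[x|D]\|^2\le C\varepsilon n.\tag{19}$$
Now (12) and exchangeability prove (17) for $\hat x_0$.

Deleting $k$ changes a field at any other site by $O(n^{-1/2})$ in $L^2$. Since $g$, $f$ and $\Pi$ are Lipschitz, (17) passes to $\hat g$ and then to $\hat x_1$. The conditional Hölder inequality also gives, for $l\ne k$,
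$$\mathbb E|\zeta_k^B-\zeta_k^{B+l}|^2\le C/n.\tag{20}$$

It remains to show that $\mathbb E[\zeta_k^B\zeta_l^B]=O(1/n)$ for $k\ne l$. Suppose that $\zeta_k^\circ$ is $\mathcal F_l$-measurable, $\zeta_l^\circ$ is $\mathcal F_k$-measurable, and each is within $O(n^{-1/2})$ of the corresponding $\zeta^B$ in $L^2$. Conditional centering gives
$$\mathbb E[\zeta_k^B\zeta_l^B]=\mathbb E[(\zeta_k^B-\zeta_k^\circ)(\zeta_l^B-\zeta_l^\circ)]-\mathbb E[\zeta_k^\circ\zeta_l^\circ].\tag{21}$$
The first term is $O(1/n)$.

For rows, take $\zeta_k^\circ=\zeta_k^{B+l}$. Rows are independent given $x$, so the last term vanishes.

For columns, center $F_k^{B+l}$ under the column law (15), with $e$ replaced by $w+x_kA_{\cdot k}+x_lA_{\cdot l}$. This changes its parameters by $O(1/n)$, so the resulting $\zeta_k^\circ$ has the required properties.

Given all other variables, the joint law of the two blocks is the product of these two laws, reweighted by
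$$\exp(-x_kx_lA_{\cdot k}^TA_{\cdot l}/\Delta).$$
Under both laws we may restrict to the event that the exponent is at most $n^{-1/4}$ in absolute value. Expand the exponential. The constant term contributes zero, and the remainder after the linear term contributes $O(1/n)$. The linear term contributes the inner product of two vectors of the form $\mathbb E[\zeta_k^\circ x_kA_{\cdot k}]$. Testing against unit vectors shows that each has norm $O(n^{-1/2})$. Thus the last term of (21) is $O(1/n)$. ∎

### 3) Expansion of the score estimate

By (17), the parameters (14) and (16) vary over $B$ with mean square $O(1/n)$. Let $\bar\vartheta$ be their average over triples. Whenever $\bar\vartheta$ is near its nominal value, Taylor expansion about $\bar\vartheta$ gives
$$\operatorname{av}F=\Gamma_F(\bar\vartheta)+n^{-1/2}\mathcal Z[F]+O_P(1/n),\qquad \mathcal Z[F]:=\sqrt n\operatorname{av}\zeta.\tag{22}$$
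The linear Taylor term averages to zero. By (18), $\|\mathcal Z[F]\|_{L^2}\le C$.

Define the unobserved quantities
$$\bar\mu_0=\operatorname{av}\frac{x\cdot\hat x_0^{\{i',j,i\}}}n,\qquad \bar\beta=\operatorname{av}\frac{s\cdot\hat g^{\{i',j\}}}n,\qquad \bar\mu_1=\operatorname{av}\frac{x\cdot\hat x_1^{\{i'\}}}n.$$
By (19), the parameters of $\hat x_0^B$ converge to $(\rho,q,q)$. By (18), those of $\hat g^B$ then converge to $(0,\gamma,\gamma)$, and those of $\hat x_1^B$ to $(\rho,q,q)$. Thus (22) applies at all three levels. Moreover, both $\hat x_0^B$ and $\hat x_1^B$ have error $\tau_x+o(1)$, so both are within $o(\sqrt n)$ of $\mathbb E[x|D^B]$ in $L^2$.

The projections in step 2 are negligible at the required precision. If $v^B$ denotes an unprojected vector, then $v^\emptyset$ lies inside half the radius with probability tending to one. On that event,
$$\|\Pi v^B-v^B\|\le C\|v^B-v^\emptyset\|^2/\sqrt n.$$
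The proof of (17) applies to unprojected vectors too. Consequently,
$$\operatorname{av}x_jf(r)=\bar\mu_1/\omega+O_P(1/n),\qquad \alpha\operatorname{av}s_ig(p_0,y_i)=\bar\beta/\omega+O_P(1/n).$$
The averages of $\phi$, $\psi$, $x_j^2$ and $s_i^2$ over active sites differ from their full averages by $o(n^{-1/2})$. Applying (22) to $F_x$ and $F_z$ therefore gives, up to $o(n^{-1/2})$,
$$\operatorname{av}\phi-\frac{\kappa_1\sigma}2-\frac{\kappa_2\bar\mu_1}\omega-\operatorname{av}\hat\Phi=\Gamma_x(u,\bar\beta,\bar\xi)+\frac{\mathcal Z[F_x]}{\sqrt n},$$
$$\alpha\operatorname{av}\psi+\nu_1u-\frac{\nu_2\bar\beta}\omega-\alpha\operatorname{av}\hat\Psi=\Gamma_z(\sigma,\bar\mu_0,\bar q)+\frac{\alpha\mathcal Z[F_z]}{\sqrt n}.$$
Adding these equations shows that $S-\mathcal Z[F_x]-\alpha\mathcal Z[F_z]$ equals (5) up to $o(1)$, with $(u,\bar\beta,\sigma,\bar\mu_0,\bar\mu_1)$ in place of $(0,\hat\beta,\rho,\hat\mu_0,\hat\mu_1)$.

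Apply (22) to $r^2$ and $p\varsigma$. It shows that these two lists differ by $O_P(n^{-1/2})$. By (8), the gradient of $\mathcal B$ in its first four arguments is $o(1)$ between them. The substitution thus changes $\sqrt n\,\mathcal B$ by $o(1)$.

Also, $\Gamma_{p\varsigma}=\mu\,c(\sigma)$ for a smooth function $c$ with $c(\rho)=c_0$, and $\bar\mu_1-\bar\mu_0=o(1)$. We obtain
$$U=S-W+o(1),\qquad W=\mathcal Z[F_x]+\alpha\mathcal Z[F_z]-\frac{\kappa_2}{\omega c_0}\big(\mathcal Z[p_1\varsigma]-\mathcal Z[p_0\varsigma]\big),\tag{23}$$
with $\|W\|_{L^2}\le C$.

### 4) The fields are locally sufficient

**Lemma 4.** *Let $F_k$ be $F_x$ at a column or $F_z$ at a row. Uniformly over $\mathcal F_k$-measurable $\eta$ with $|\eta|\le1$,*
$$\|\mathbb E[\eta F_k|D]\|_{L^2}=o(1).$$

*Proof.* Fourth moments are bounded, so it suffices to prove convergence in $L^1$.

*Rows.* We prove a slightly stronger statement. Let $I$ consist of one or two rows, and allow one column to be deleted from the data and from the estimates. Let $v$ be the vector $\hat x_0$ with all these sites also deleted. By (17), using $v$ changes the fields negligibly.

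Write $\langle\cdot\rangle$ for posterior expectation given the remaining data. We may additionally reveal all entries of the rows $A_I$, which are independent of $x$ and of that data. By Lemma 2(c), two posterior draws satisfy
$$\|x-v\|^2/n=\tau_x+o(1),\qquad (x-v)\cdot(x'-v)/n=o(1).$$
Expanding the square and integrating over $A_I$ gives, for each $t\in\mathbb R^I$,
$$\mathbb E\Big|\Big\langle\eta\big(e^{\mathrm it\cdot A_I(x-v)}-e^{-\tau_x\|t\|^2/2}\big)\Big\rangle\Big|^2=o(1).$$
Let $\varphi_a$ be the density of $\mathcal N(0,aI)$, and let $k_0$ be a polynomial times $\varphi_\Delta$. By Plancherel's theorem,
$$\big\langle\eta\,k_0(z-A_Ix)\big\rangle-\langle\eta\rangle\,(k_0*\varphi_{\tau_x})(z-A_Iv)$$
tends to zero in $L^2(\mathbb P\otimes dz)$. The tails in $z$ are uniformly small, so it also tends to zero in $L^1$.

Now $F_z$ is a finite sum of polynomials in $w$ times functions of $(p,z,y)$. The latter factors can be truncated, by the moment bounds. Against any bounded function of the data, we may therefore compute as if $A_Ix=A_Iv+\sqrt{\tau_x}N'$. Under that law, $\mathbb E[F_z|P,Y]=0$. This proves the lemma for rows.

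The same argument with two rows gives
$$\big\|\mathbb E[(s_i-\hat g_i)(s_{i'}-\hat g_{i'})\,|\,D^{\{j\}}]\big\|_{L^2}=o(1),\qquad \hat g=\hat g^{B+j}.$$
Square this and sum over pairs of active rows. Inactive rows carry only an $O(\varepsilon)$ fraction of $\|s\|^2$. Hence two posterior draws given $D^{\{j\}}$ satisfy
$$(s-\hat g)\cdot(s'-\hat g)/n=o(1).\tag{24}$$

*Columns.* Put $\mathbf d=(e/\Delta-\hat g)/\sqrt n$. By (15), given $\mathcal F_j$, the block is within $o(1)$ in total variation of
$$x_j\sim P_X,\qquad \sqrt nA_{\cdot j}\sim\mathcal N\big(x_j(\hat g/\sqrt n+\mathbf d),I\big).$$
We may set $\eta=0$ when $\|\mathbf d\|>C$. Fix $x_j=t$, and average this Gaussian law with weight $\eta$ over the posterior given $D^{\{j\}}$. Its density relative to $\mathcal N(t\hat g/\sqrt n,I)$ differs from $\langle\eta\rangle$ by a function whose squared $L^2$ norm is
$$\big\langle\eta\bar\eta'\,(e^{t^2\mathbf d\cdot\mathbf d'}-1)\big\rangle.$$
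This is $o(1)$ by (24), so we may compute with $\mathbf d=0$.

The posterior of $x_j$ is then proportional to $P_X(dx)\exp(xr-\|\hat g\|^2x^2/2n)$. Since $\|\hat g\|^2/n\to\gamma$ and $\mathbb E[F_x|R]=0$, the claim follows. ∎

### 5) Proof of Proposition 1

Let $\ell_k$ be the score term of site $k$, and put $S^k=S-\ell_k/\sqrt n$. Both $S^k$ and $V^k$ are $\mathcal F_k$-measurable, and $\mathbb E_k\zeta_k=0$. Hence
$$\mathbb E\big[\mathcal Z[F]e^{\mathrm itS}V\big]=\sqrt n\operatorname{av}\mathbb E\big[\zeta_ke^{\mathrm itS^k}(V-V^k)\big]+\sqrt n\operatorname{av}\mathbb E\big[\zeta_k(e^{\mathrm itS}-e^{\mathrm itS^k})V\big].\tag{25}$$

Take $F=F_x$ or $F_z$, so that $\mathbb E_kF_k=o(1)$ in $L^2$. The difference $V-V^k$ is a function of $D$, and $n\operatorname{av}\mathbb E|V-V^k|^2\le CL$. By Lemma 4 and Cauchy–Schwarz, the first term of (25) is $o(1)$.

In the second term, expand the exponential, replace $V$ by $V^k$, and apply $\mathbb E_k$. The result is
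$$\mathrm it\,\mathbb E[F\ell]\,\mathbb E[e^{\mathrm itS}V]+o(1),$$
where $\mathbb E[F\ell]$ is computed in the scalar channel.

For $\mathcal Z[p_1\varsigma]-\mathcal Z[p_0\varsigma]$, collect the terms belonging to each row. Their difference is $o(1)$ in $L^2$, since $\hat x_1$ and $\hat x_0$ are within $o(\sqrt n)$ of each other. Both terms of (25) then vanish.

By (9), this proves (13) with $W$ in place of $S-U_\varepsilon$. The same computation with $S$ in place of $e^{\mathrm itS}V$ gives $\mathbb E[WS]=\mathcal J+o(1)$.

By (23), we can let $M(\varepsilon)\to\infty$ so slowly that the clipped versions of $U$ and $S-W$ differ by $o(1)$ in $L^2$. The latter is bounded in $L^2$, and differs from $S-W$ by $o(1)$ in $L^{4/3}$. As $S$ is bounded in $L^4$, all three assertions hold for the clipped $U$. The estimates are uniform over the active set, so they survive bagging. ∎

## Appendix D. Proof of Theorem 2

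First take bounded scalar scores.

*Step 1: averaging over scales.* Fix a large integer $N$. Write $W_k=S-U_{\varepsilon_k}$. Each $U_{\varepsilon_k}$ is stable. By Proposition 1 with $t=0$, we can choose $\varepsilon_1>\varepsilon_2>\cdots$ successively so that, for $k<l$ and large $n$,
$$\mathbb E[W_kW_l]=\mathbb E[SW_l]-\mathbb E[U_{\varepsilon_k}W_l]=\mathcal J+O(1/N).$$
Let $\bar U$ be the average of the first $N$ statistics, and $\bar U'$ that of the next $N$. Since $\mathbb EW_k^2\le C$,
$$\mathbb E(S-\bar U)^2=\mathcal J+O(1/N),\qquad \mathbb E(\bar U-\bar U')^2=O(1/N).$$
In particular, $\mathcal J\ge0$.

Let $V$ be any stable sequence with $|V|\le1$. With $\bar U$ fixed, $e^{-\mathrm it\bar U}V$ is stable, uniformly for bounded $t$. Choose the second group of scales so small that (13) holds for these test statistics with error $1/N$.

Then $\Theta(t)=\mathbb E[e^{\mathrm it(S-\bar U)}V]$ satisfies $\Theta'(t)=-t\mathcal J\Theta(t)+O(N^{-1/2})$. Solving this equation gives
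$$\limsup_n\Big|\mathbb E[e^{\mathrm it(S-\bar U)}V]-e^{-t^2\mathcal J/2}\,\mathbb EV\Big|\le\frac{C|t|}{\sqrt N}.\tag{26}$$
The right side does not depend on the stability constant of $V$.

*Step 2: removing the stability requirement.* Let $V_0=\mathbb E[e^{\mathrm itS}|D]$, which is not known to be stable. Consider the larger model of size $\omega>1$, and mark its quantities by $+$. Keep the normalization $n^{-1/2}$ for its score. It is regular by Lemma 2(a), so (26) holds for it, and $\mathcal J^+\to\mathcal J$ as $\omega\downarrow1$.

In that model, let $V$ be the bagged version of the complex conjugate of $V_0$, using subsamples with exactly $m$ rows and $n$ columns. It is stable by (12).

Each subsample has law within $O(\sqrt{\omega-1})$ of the original model, and its score is within $O(\sqrt{\omega-1})$ of $S^+$ in $L^2$. Hence, for large $n$,
$$\mathbb E[e^{\mathrm itS^+}V]=\|V_0\|_{L^2}^2+O(\sqrt{\omega-1}),\qquad \mathbb E|V|\le\|V_0\|_{L^2}+O(\sqrt{\omega-1}).$$
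Applying (26) to the test statistic $e^{\mathrm it\bar U^+}V$ gives
$$|\mathbb E[e^{\mathrm itS^+}V]|\le e^{-t^2\mathcal J^+/2}\,\mathbb E|V|+O(N^{-1/2}).$$
Let $n\to\infty$, then $N\to\infty$, then $\omega\downarrow1$. We obtain
$$\limsup_n\|V_0\|_{L^2}\le e^{-t^2\mathcal J/2}.$$

In the original model, (26) with $V=1$ says that $\mathbb E[V_0e^{-\mathrm it\bar U}]=e^{-t^2\mathcal J/2}+O(N^{-1/2})$. Expanding the square now yields
$$\limsup_n\mathbb E\Big|\mathbb E[e^{\mathrm it(S-\bar U)}|D]-e^{-t^2\mathcal J/2}\Big|^2\le\frac{C|t|}{\sqrt N}.$$
Thus the conditional law of $S-\bar U$ given $D$ tends weakly in probability to $\mathcal N(0,\mathcal J)$, as $n\to\infty$ and then $N\to\infty$. Second moments are uniformly bounded, so the conditional means converge too:
$$\lim_{N\to\infty}\limsup_n\mathbb E|\hat S-\bar U|=0.\tag{27}$$
It follows that
$$\operatorname{Law}(S-\hat S\,|\,D)\Rightarrow\mathcal N(0,\mathcal J)\quad\text{in probability}.\tag{28}$$

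*Step 3: the likelihood ratio.* Conditional expectation is an $L^2$ contraction, and (3) is a continuous quadratic form in the scores. Truncation and the Cramér–Wold device therefore extend (28) to the vector scores of Assumption 1. In that case $\mathcal J=\mathcal I_c-\mathcal I$, where
$$\mathcal I_c=\mathbb E\phi\phi^T+\alpha\mathbb E\psi\psi^T.$$
Since $S\Rightarrow\mathcal N(0,\mathcal I_c)$, factoring characteristic functions in (28) gives $\hat S\Rightarrow\mathcal N(0,\mathcal I)$. Bounded fourth moments give convergence of the covariance.

The likelihood ratio of the complete data $(x,A,z,y)$ is a product over the $x_j$ and the $(z_i,y_i)$. By Assumption 1(b) and the standard LAN expansion [21, Ch. 7], it is uniformly integrable and equals
$$\exp\big(h_n^TS-\tfrac12h_n^T\mathcal I_ch_n\big)+o_P(1).$$
The marginal likelihood ratio is its conditional expectation given $D$. Truncating and applying (28), we find that this equals
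$$\exp\big(h_n^T\hat S+\tfrac12h_n^T\mathcal Jh_n-\tfrac12h_n^T\mathcal I_ch_n\big)+o_P(1),$$
which proves (7). ∎

## Appendix E. Proofs of Theorems 3 and 4

### 1) Theorem 3

We follow the likelihood-process method of [23]. Let $L(h)$ be the likelihood ratio in (7), for $h\in\sqrt n(\Lambda-\lambda)$. Tile this domain by boxes $Q$ with side lengths between $1$ and $2$.

Fix $k>d$. Morrey's inequality, applied to $L^{1/k}$, gives a continuous version of $L$ with
$$\sup_QL\le C\int_QL(h)\big(1+\|\nabla\log L(h)\|^k\big)\,dh.\tag{29}$$
The same integral controls a Hölder seminorm of $L^{1/k}$. Marginal scores are conditional expectations of complete-data scores, so their moments are bounded uniformly in the parameter. Hence $L$ is tight on compact sets, and (7) holds uniformly on them.

Let $E_t=\{\sqrt n\|\tilde\lambda-\lambda\|\le t\}$. For $\|h\|>2t$, Assumption 2 bounds the probability of $E_t$ under $\lambda+h/\sqrt n$ by $C\|h\|^{-2d-2}$. Change measure in (29) and apply Cauchy–Schwarz. Summing over boxes at distance more than $R>2t$ from the origin gives
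$$\mathbb E_\lambda\Big[1_{E_t}\sum_Q\sup_QL\Big]\le C\int_{\|h\|>R}\|h\|^{-d-1}dh\le C/R.$$
Also, $\mathbb P_\lambda(E_t^c)\to0$ as $t\to\infty$, uniformly in $n$. Both the supremum and the integral of $L$ outside a large ball are therefore negligible.

If $\mathcal Ih=0$ for some $h\ne0$, then (7) would give $L(ah)\to1$ for every $a$, contradicting this tail bound. So $\mathcal I$ is positive definite. Maximizing the uniform quadratic approximation proves (a). Multiplying by the prior density and normalizing proves (b). ∎

### 2) Theorem 4

*Uniformity.* The constants and the moduli in $\varepsilon$ in Appendices C and D depend on $\lambda$ only through the bounds of Assumption 1 and the scalar quantities. These quantities are continuous on $\Lambda_0$ by Lemma 2(a). Moreover, $q$, $\gamma$, $\tau_x$, $c_0$, $1-e_xe_z$ and $|\det K|$ are bounded away from zero there. One choice of score truncation, clipping levels and scales therefore achieves any prescribed accuracy in (27) throughout $\Lambda_0$.

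*Local perturbations.* The arguments also apply along deterministic sequences $\lambda_n=\lambda+h_n/\sqrt n$ with $h_n$ bounded. The accuracy of the signal estimator transfers by contiguity of the complete data.

Overlap convergence transfers as well. The joint law of the data and two posterior draws of $(x,z)$ changes by the density $L_cL_c'/L$, where $L_c,L_c'$ are their complete-data likelihood ratios. Under $\lambda_n$, the variables $L_c$, $L_c'$ and $1/L$ are tight. This gives contiguity of the two-draw laws.

Thus (7) and (27) hold at $\lambda_n$. Comparing the expansions (7) at $\lambda$ and at $\lambda_n$ gives
$$\hat S(\lambda_n)=\hat S(\lambda)-\mathcal Ih_n+o_P(1).\tag{30}$$

*The one-step estimator.* With arbitrarily high probability, $\lambda'$ belongs to a bounded number of grid points near $\lambda$. This number is uniform in $\lambda$ by Assumption 2. A union bound lets us use (27) and (30) at $\lambda'$. Substitution in (6) gives
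$$\sqrt n(\hat\lambda-\lambda)=\mathcal I^{-1}\hat S(\lambda)+\text{error},$$
where the tuning constants make the error arbitrarily small in probability. Theorem 3(a) gives the asserted bound.

*Cost.* Algorithm 1 needs $O(n^3)$ bagged vectors, each an average of vectors of norm $O(\sqrt n)$. Polynomially many random subsamples approximate all of them to within $n^{-3}$, with probability tending to one. The subsequent fields are Lipschitz functions of these vectors, so this changes (23) by $o_P(1)$. The outer average is of a bounded scalar, and $n$ subsamples suffice for it. The number of scales does not depend on $n$. ∎
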